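# The complexity of Green's functions of quantum impurity models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Static properties of fermionic impurity models were recently shown to be computable in classical polynomial time. The equilibrium Green's function, which dynamical mean-field theory requires, was left open. We prove three results.

1. In imaginary time it is computable in classical polynomial time, for every bath.
2. In real time it is computable in classical polynomial time for piecewise analytic baths with power or logarithmic singularities. This also holds out of equilibrium and at strong coupling. The previous bound for such dynamics was quasi-polynomial.
3. In real time with a general bath it is BQP-hard, even in equilibrium with a static quartic Hamiltonian.

Both algorithms are deterministic and subpolynomial in the inverse error.

## 1. Problem and results

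### 1.1 The model

An impurity with a fixed number of fermionic modes is coupled to free modes $b=(b_1,\dots,b_n)^T$:

$$H(t)=V(t)+b^\dagger hb+b^\dagger gF+F^\dagger g^*b. \tag{1}$$

Here $F=(F_1,\dots,F_m)^T$ consists of odd impurity operators, with $m$ fixed. The impurity operator $V(t)$ is even, Hermitian, and piecewise constant with polynomially many pieces. We rescale time so that $\|V\|,\|h\|,\|g\|,\|F_a\|\le1$. Taking the $F_a$ to be Majorana operators gives the general model of [3].

The bath enters through the $m\times m$ positive matrix measure $\mu(A)=g^*1_A(h)g$ on $[-1,1]$. Continuum baths are weak limits of finite ones. We allow two initial states.

- **(G)** The Gibbs state of the coupled system at inverse temperature $\beta$, with $V=V_0$. Equilibrium is the case $V(t)\equiv V_0$.
- **(P)** An even impurity state times the thermal states of a fixed number of leads. Each lead has its own positive temperature and its own chemical potential in $[-1,1]$. In this case we set the contour parameter $\beta$ to $0$.

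A point $y$ of the time contour has a coordinate $x\in[-\beta/2,t]$ and a branch $\pm$. Its complex time is $z=x$ for $x\ge0$ and $z=\pm i|x|$ for $x<0$. The contour goes out along $+$ and returns along $-$, so $z$ follows $i\beta/2\to0\to t\to0\to-i\beta/2$. For $x<0$ we use $V_0$.

Let $O$ be a product of a fixed number of impurity operators placed at contour points, each of definite parity and norm at most one. We want

$$G=\frac{\operatorname{Tr}\,[\mathcal T(e^{-i\int H\,dz}\,O)\,\rho_*]}{\operatorname{Tr}\,[\mathcal T(e^{-i\int H\,dz})\,\rho_*]}. \tag{2}$$

Here $\mathcal T$ is fermionic contour ordering, and $\rho_*$ is the identity in case (G) and the initial state in case (P). Formula (2) includes imaginary-time (Matsubara), real-time and multi-point Green's functions. Throughout, $T=2+\beta+t$.

### 1.2 Best previous results

Bravyi and Gosset [3] computed the ground energy in quasi-polynomial time. Arunachalam et al. [4] and Jiang et al. [5] made this polynomial. They also computed the partition function and static thermal observables in time $\mathrm{poly}(n,\beta,1/\varepsilon)$.

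Both papers prove BQP-hardness of dynamics, but out of equilibrium. The program is stored in the initial state in [4], and in a time-dependent Hamiltonian in [5]. Jiang et al. ask whether their compression methods can be adapted to some dynamical problems. El Harzli et al. [6] point out that the new algorithms cover the Green's function on neither time axis, and that its hardness in equilibrium is open. This is the quantity that Bauer et al. [10] proposed to compute on a quantum computer.

For real-time dynamics from a product state with an analytic bath, Thoenniss, Vilkoviskiy and Abanin [7] show that $O(\log^2(t/\varepsilon))$ pseudomodes give observables to error $\varepsilon$. Solving the resulting model costs $\exp O(\log^2(t/\varepsilon))$. They suggest that the true complexity is polynomial. Huang et al. [8] refine the mode counts and treat singular densities. For the bosonic Ohmic bath, a polynomial bound is given in [9].

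### 1.3 New results

**Definition.** Fix $\theta\in(0,\pi/8]$ and $K\ge1$. Fix a finite set $\Omega\subset[-1,1]$ containing $\pm1$ and the chemical potential, which is $0$ in case (G). For each two consecutive points of $\Omega$, take the open rhombus having them as opposite vertices, with half-angle $2\theta$ there.

We call $\mu$ *regular* if off $\Omega$ it has a density $J$ that is holomorphic in these rhombi and satisfies

$$r\,|v^*J(\omega)v|\le K\Big(v^*\mu\big(\{\omega':r/2\le|\omega'-\nu|\le r\}\big)v+r^2|v|^2\Big)\qquad(v\in\mathbb C^m). \tag{3}$$

Here $\nu$ is the nearer real vertex and $r=|\omega-\nu|$. Atoms on $\Omega$ are allowed. For computation we also assume that $\|J(\omega)\|\le Kr^{-1+1/K}$, and that $J$ and the other numerical data can be evaluated in time polynomial in the number of bits.

Condition (3) holds for the usual singularities. Suppose $J$ is bounded away from the real vertices. Suppose that near each vertex, with $\zeta=\pm(\omega-\nu)$, it is a finite sum of terms $J_i\zeta^{a_i}\log^{k_i}\zeta$ with $a_i>-1$ and integers $k_i\ge0$, plus $O(|\zeta|)$. The scalar functions involved lie in a finite-dimensional dilation-invariant space. By equivalence of norms, each $p$ in that space satisfies $r|p(\zeta)|\le C\int_{r/2}^r|p|$ for $|\zeta|=r$ in the sector. This gives (3). Flat and semicircular bands, gaps, power-law pseudogaps and logarithmic van Hove singularities are therefore covered.

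**Theorem 1.** Suppose that either

- **(a)** $t=0$, the state is (G), and the bath is an arbitrary $n$-mode bath; or
- **(b)** $t$ is arbitrary, the state is (G) or (P), and the bath (each lead) is regular.

Then a deterministic classical algorithm computes $G$ to additive error $\varepsilon\in(0,1/2)$ in time

$$T^{O(1)}\exp O\Big(\sqrt{\log T\,\log(1/\varepsilon)}\Big),$$

multiplied by $\mathrm{poly}(n)$ in case (a). For (G) it also computes the ratio of the full partition function to that of the bath, to relative error $\varepsilon$. The constants depend only on the impurity size, $m$, the number of leads and the regularity data.

The bound is at most $T^{O(1/\delta)}\varepsilon^{-\delta}$ for every $\delta\in(0,1]$. So even for the partition function it improves the precision dependence of [4, 5], while remaining polynomial in $\beta$.

Some hypothesis on the bath is needed in (b), unless BPP = BQP.

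**Theorem 2.** Consider static Hamiltonians (1) with a constant-size impurity, a number-conserving quartic interaction and an arbitrary finite bath. Let $d$ be an impurity annihilation operator and $\rho_\beta$ the Gibbs state of $H$. Estimating $\operatorname{Tr}(\rho_\beta\, e^{iHt}de^{-iHt}d^\dagger)$ to error $1/\mathrm{poly}(n)$, for $\beta,t\le\mathrm{poly}(n)$, is BQP-hard.

### 1.4 Method

We take the theme of off-diagonal low rank from Bini, Massei and Robol [1]. They show that the off-diagonal blocks arising in cyclic reduction keep rapidly decaying singular values even as the spectral gap becomes small. Their proof uses displacement rank and Beckermann's rational-function bound [2]. The resulting hierarchical low-rank structure makes elimination fast.

Blockwise Taylor expansion yields a similar structure for the kernel obtained by eliminating the bath, which is gapless at the Fermi level. By itself it gives $O(\log^2(T/\varepsilon))$ rank-one terms across each time, and hence quasi-polynomial cost. Two new steps give polynomial cost.

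- Lemma 3 provides a norm in which every block has size $O(1)$ and which controls all interacting correlators.
- Lemma 6 truncates the many-body expansion, with an error bound that does not grow with $T$.

The hybridization expansion [11], separable representations of its lines [12] and hierarchical block partitions [13] are standard. The contour rotation follows [7]. Weighted particle budgets appear for static problems in [4, 5], and Lemma 3 plays the role of their enlarged impurity. The final differential equation resembles the hierarchical equations of motion [14].

## 2. Eliminating the bath

Let $\mathcal A$ be the Grassmann algebra generated by symbols $F_a(y),F_a^\dagger(y)$, with integrable coefficient functions. Give it the $L^1$ norm with respect to arclength, summed over indices and degrees. It is a Banach algebra whose even elements are central.

For a finite bath, let $\Phi(P)$ be the numerator of (2) with $OP$ in place of $O$. In case (G), divide it by the bath partition function. Let $Z$ be the denominator, normalized in the same way. Then $G=\Phi(1)/Z$ and $Z\ge e^{-(1+2m)\beta}$.

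Real-time propagators are unitary, and the imaginary-time lengths add up to $\beta$. Hölder's inequality for Schatten norms therefore gives

$$|\Phi(P)|\le Z\|P\|. \tag{4}$$

The same holds with bath operators inserted, each contributing its operator norm.

Write $\langle\cdot\rangle_0$ for the contour-ordered expectation in the free bath. Then

$$\langle b(y)b^\dagger(y')\rangle_0=e^{-ih(z-z')}\big(1_{y\succ y'}-N\big), \tag{5}$$

where $\succ$ is the contour order and the occupation matrix $N$ commutes with $h$. Let $\Phi_0$ be the functional $\Phi$ for the impurity alone. Expanding in $g$ and applying Wick's theorem gives

$$\Phi(P)=\Phi_0(e^QP),\qquad Q=-\iint F^\dagger(y)\Delta(y,y')F(y')\,dz\,dz', \tag{6}$$

with $\Delta=g^*\langle b(y)b^\dagger(y')\rangle_0\,g$. In case (G),

$$\Delta(y,y')=\pm\int e^{-i\omega u}\varphi_\tau(\omega)\,d\mu(\omega),\qquad \varphi_\tau(\omega)=\frac{e^{-\omega\tau}}{1+e^{-\beta\omega}}. \tag{7}$$

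If $y\succ y'$, the sign is $+$ and $u-i\tau=z-z'$. Otherwise the sign is $-$ and $u-i\tau=z-z'-i\beta$. In both cases $u$ is real and $0\le\tau\le\beta$.

Put $\tau_*=\min(\tau,\beta-\tau)$. Checking the real–real, real–imaginary and imaginary–imaginary cases gives

$$|u|+\tau_*\ge|x-x'|. \tag{8}$$

We also have

$$\varphi_\tau(\omega)\le e^{-|\omega|\tau_*}\quad(\omega\in\mathbb R),\qquad |\varphi_\tau(\omega)|\le2\quad(|\operatorname{Im}\omega|\le|\operatorname{Re}\omega|). \tag{9}$$

For the second bound, assume by symmetry that $\operatorname{Re}\omega\ge0$. If $\beta|\operatorname{Im}\omega|\le\pi/2$, then $|1+e^{-\beta\omega}|\ge1$. Otherwise $|1+e^{-\beta\omega}|\ge1-e^{-\pi/2}$.

In case (P), $\Delta$ is a sum over leads of terms (7), with $\varphi_\tau$ replaced by the lead's Fermi function or its complement. Set $\tau_*=0$. Then (8) holds, and (9) holds with $\omega$ measured from the chemical potential.

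If finite baths converge weakly to $\mu$, then $Q$ converges in $\mathcal A$. So (6) defines the thermodynamic limit, and (4) persists.

## 3. A scale-independent bound on insertions

For $\nu\in\mathbb R$ and $\ell\ge1$, put

$$\kappa(\omega)=\frac1{1+\ell^2(\omega-\nu)^2},\qquad R=R_{\nu,\ell}=\Big(\int\kappa\,d\mu+\ell^{-2}I\Big)^{1/2}.$$

A *source* is an element of one of the two forms

$$\alpha=\int E(z)\,F^\dagger(y)Rp(z)\,dz,\qquad \alpha=\int E(z)\,p(z)^TRF(y)\,dz.$$

The integral is over a straight piece of one branch, of length at most $\ell$. The function $E$ is a multiple of $e^{-i\nu z}$ in the first form and of $e^{i\nu z}$ in the second, with $|E|\le1$ on the piece. The vector $p$ is continuously differentiable. Define

$$[\alpha]=\sup|p|+\ell\sup|p'|.$$

The norm $\|\alpha\|$ can be of order $\ell\|R\|[\alpha]$, so the next bound is much stronger than (4).

**Lemma 3.** For all $P\in\mathcal A$ and all sources $\alpha_1,\dots,\alpha_r$, each with its own $\nu$ and $\ell$,

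$$|\Phi(P\alpha_1\cdots\alpha_r)|\le Z\|P\|\prod_{i=1}^r(6+\sqrt m)[\alpha_i].$$

*Proof.* It suffices to treat finite baths, since $R$ and $\Phi$ converge under weak limits. Take a source of the first form and set

$$f(z)=E(z)\,\kappa(h)gR^{-1}p(z).$$

Then $ERp=g^*f+\ell^{-2}ER^{-1}p$. Accordingly write $\alpha=\alpha^{(1)}+\alpha^{(2)}$. Since $\|R^{-1}\|\le\ell$, we have $\|\alpha^{(2)}\|\le\sqrt m\,[\alpha]$.

The identity $\kappa^2+\ell^2(\omega-\nu)^2\kappa^2=\kappa$ gives

$$\|\kappa(h)gR^{-1}\|\le1,\qquad\|(h-\nu)\kappa(h)gR^{-1}\|\le1/\ell. \tag{10}$$

Let the piece run from $y_0$ to $y_1$ in contour order. Define the bath insertion

$$X=b^\dagger(y_0)f(z_0)-b^\dagger(y_1)f(z_1)+\int_{y_0}^{y_1}b^\dagger(y)\,(\partial_z+ih)f(z)\,dz.$$

The operator $b^\dagger v$ has norm $|v|$. By (10), the operator norms in $X$ total at most $3[\alpha]$.

Contract $X$ with $b(y)$ using (5). The integrand is a derivative of $e^{ihz}f(z)$, so the terms containing $N$ cancel. The remaining terms give $\langle b(y)X\rangle_0=f(z)$ inside the piece and $0$ outside it. Hence the contraction of $X$ with the coupling $-i\int(b^\dagger gF+F^\dagger g^*b)\,dz$ is $-i\alpha^{(1)}$.

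For a source of the second form, use the row vector $f=Ep^TR^{-1}g^*\kappa(h)$ and

$$X=f(z_1)b(y_1)-f(z_0)b(y_0)-\int_{y_0}^{y_1}(f'-ifh)\,b(y)\,dz.$$

The same conclusions follow.

Now Wick-order a product of $k$ such insertions with respect to the free bath, breaking ties between equal contour points in a fixed way. In the expansion in $g$, every factor of a Wick-ordered product must contract with a coupling vertex. Therefore

$$\Phi(P\,{:}X_1\cdots X_k{:})=(-i)^k\,\Phi(P\alpha^{(1)}_1\cdots\alpha^{(1)}_k).$$

On the other hand, writing $X_A$ for the ordered product over $A$,

$${:}X_1\cdots X_k{:}=\sum_{A\subseteq\{1,\dots,k\}}\pm\langle X_A\rangle_0\,X_{A^c}.$$

This is the expansion of ${:}e^Y{:}=e^Ye^{-\langle Y^2\rangle_0/2}$, where $Y$ is a combination of the $X_i$ with Grassmann coefficients. Apply Hölder's inequality to the free and the interacting expectation in each of the $2^k$ terms. This yields

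$$|\Phi(P\alpha^{(1)}_1\cdots\alpha^{(1)}_k)|\le Z\|P\|\prod_i6[\alpha_i].$$

Finally, expand $\prod_i(\alpha_i^{(1)}+\alpha_i^{(2)})$ and absorb the factors $\alpha_i^{(2)}$ into $P$. ∎

## 4. Hierarchical low-rank structure of the kernel

We need only a Taylor expansion, which can be read as the simplest case of the displacement argument of [1, 2].

**Lemma 4.** Let $k$ be an entire $m\times m$ matrix function with $\|k(\zeta)\|\le C$ for $|\zeta|\le4$. Then for $|\xi|,|\xi'|\le1$,

$$k(\xi-\xi')=\sum_{j\ge0}\xi^jk_j(\xi'),\qquad \|k_j(\xi')\|,\ \|k_j'(\xi')\|\le C2^{-j}.$$

*Proof.* The kernel $M(\xi,\eta)=(\eta-\xi)^{-1}$, for $|\xi|\le1$ and $|\eta|=2$, has displacement rank one: $M\eta-\xi M=1$. Beckermann's identity says that $M-r(\xi)Mr(\eta)^{-1}$ has rank at most $\deg r$.

For these two sets the Zolotarev function is $r(\xi)=\xi^q$. The low-rank part is then $\sum_{j<q}\xi^j\eta^{-j-1}$, and the remainder is at most $2^{-q}$. Substituting in Cauchy's formula gives the expansion, with

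$$k_j(\xi')=\frac1{2\pi i}\oint_{|\eta|=2}k(\eta-\xi')\,\eta^{-j-1}d\eta.$$

Thus $\|k_j\|\le C2^{-j}$ for $|\xi'|\le2$, and Cauchy's estimate bounds the derivative. ∎

Let $L=\lceil\log_2T\rceil$. Bisect $[-2^L,2^L)$ repeatedly, down to intervals of length one, called *cells*. The intervals of this tree are called *dyadic*. The root has depth $0$ and the cells have depth $L+1$.

**Proposition 5.** Under either hypothesis of Theorem 1, we can write $Q=\sum_eQ_e$ with $\sum_e\|Q_e\|<\infty$. Each term, called a *line*, has the form

$$Q_e=\iint_{x<x'}a_e(x)\,a'_e(x')\,dx\,dx', \tag{11}$$

where $a_e(x)$ and $a'_e(x)$ are linear in the generators at coordinate $x$. There are constants $D,N_0,K_0\ge1$ such that the following hold.

1. Each line has an integer *degree* $d(e)\ge1$ and a *span* containing its support. The span is a union of at most $D$ consecutive dyadic intervals of equal length. We say that $e$ *covers* these intervals.
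2. Each dyadic interval is covered by at most $N_0$ lines of each degree.
3. With $w_e=K_0e^{-d(e)/2}$, every finite set $A$ of lines satisfies

$$\Big|\Phi\Big(\prod_{e\in A}(1-e^{-Q_e})\Big)\Big|\le Z\prod_{e\in A}w_e. \tag{12}$$

*Proof.* Choose an integer $s$ with $(s/2-2)\sin\theta\ge5$, taking $\theta=\pi/8$ in case (a). Two dyadic intervals of length $\ell$ are *separated* if their distance is at least $s\ell$. A *far block* is a separated pair whose parents are not separated. A *near block* is a non-separated pair of cells.

These blocks partition the $(x,x')$ square. The convex hull of the two intervals of a block consists of at most $D=2s+4$ dyadic intervals of their length, and will be the span of its lines. Each dyadic interval occurs in this way for $O(1)$ blocks.

Restrict each block to the contour. Fix the two branches and, in case (P), the lead. Split blocks on the diagonal into $x<x'$ and $x>x'$. The contour order is then constant on each piece.

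**Far blocks.** Across a block, $u$ and $\tau$ vary by at most $2\ell$. By (8), one of two cases holds on the whole block.

*Case A: $\tau_*\ge5\ell$.* This always applies when $t=0$. Keep (7) as a single term $\Delta_\nu$, with $\nu=0$.

*Case B: $|u|\sin\theta\ge5\ell$, and $u$ has constant sign.* Between consecutive points of $\Omega$, deform the integral (7) to the two sides of the isosceles triangle with base angle $\theta$. Use the half-plane in which $e^{-i\omega u}$ decays. No pole of $\varphi_\tau$ is crossed, and small arcs at the vertices contribute nothing because $r\|J\|\to0$. Let $\Delta_\nu$ collect the at most two sides that meet $\nu$, and the atom at $\nu$. Then $\Delta=\sum_{\nu\in\Omega}\Delta_\nu$.

For each term, choose base points $z_c,z_c'$ in the two closed intervals that maximize $|e^{-i\nu z}|$ and $|e^{i\nu z'}|$ respectively. Put $\xi=(z-z_c)/\ell$ and $\xi'=(z'-z'_c)/\ell$, both of modulus at most one. Then

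$$\Delta_\nu(y,y')=e^{-i\nu(z-z_c)}\;\tilde k(\xi-\xi')\;e^{i\nu(z'-z'_c)}.$$

Here $\tilde k(\zeta)$ is the integral defining $\Delta_\nu$ at the base points, with the extra factor $e^{-i(\omega-\nu)\ell\zeta}$. We claim that

$$|v^*\tilde k(\zeta)v|\le C\,v^*R_{\nu,\ell}^2\,v\qquad(|\zeta|\le4) \tag{13}$$

for a constant $C$.

In Case A, (9) bounds the scalar integrand by $e^{-\ell|\omega|}$. This is at most $\kappa(\omega)$, since $e^a\ge1+a^2$ for $a\ge0$. So (13) holds with $C=1$.

In Case B, at distance $r$ from $\nu$ on a side, the scalar integrand is at most $2e^{-5\ell r}e^{4\ell r}$. By (3) and Fubini's theorem, each side contributes at most

$$2K\int\Big(\int_{|\omega-\nu|}^{2|\omega-\nu|}e^{-\ell r}\frac{dr}r\Big)v^*d\mu(\omega)v+2K|v|^2\int_0^\infty re^{-\ell r}dr\ \le\ 2K\,v^*R^2v.$$

The atom contributes at most $v^*\mu(\{\nu\})v\le v^*R^2v$. The measure of a single lead is dominated by the total measure, so this also covers case (P). This proves (13).

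The operator norm is at most twice the numerical radius. Hence $k=R^{-1}\tilde kR^{-1}$ has norm at most $2C$ for $|\zeta|\le4$. Apply Lemma 4 to $k$, and split each $k_j$ into its $m$ rows.

This gives $m$ lines of degree $j+1$. Each is a product $Q_e=\pm\alpha\alpha'$ of two sources, with

$$[\alpha]\le1+j,\qquad[\alpha']\le4C2^{-j}.$$

The two intervals are disjoint, so $Q_e$ has the form (11). Also $Q_e^2=0$, so $1-e^{-Q_e}=Q_e$.

**Near blocks.** Use any base pair in the piece, with $\nu=0$, $\ell=1$ and no factor $R$. Since $\mu$ is supported in $[-1,1]$, we have $\|\tilde k(\zeta)\|\le2e^4$ for $|\zeta|\le4$. Lemma 4 gives $m$ lines of the form (11) and degree $j+1$, with $\|Q_e\|=O(2^{-j})$. Hence $\|1-e^{-Q_e}\|=O(2^{-j})$.

To obtain (12), apply Lemma 3 with the near factors collected in $P$, and use $(1+j)2^{-j}=O(e^{-j/2})$. ∎

## 5. Truncating the many-body expansion

For a finite set $S$ of lines, put

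$$\mathfrak m(S)=\Phi_0\Big(\prod_{e\in S}(e^{Q_e}-1)\Big).$$

Because $\sum\|Q_e\|<\infty$, the series $\sum_SC^{|S|}|\mathfrak m(S)|$ converges for every $C>0$. By (6),

$$\sum_S\mathfrak m(S)=\Phi(1),\qquad\sum_{S\supseteq A}\mathfrak m(S)=\Phi\Big(\prod_{e\in A}(1-e^{-Q_e})\Big). \tag{14}$$

The terms $\mathfrak m(S)$ can be very large and cancel, so a union bound over discarded sets is not enough. We use only the sums (14).

The *load* of $S$ on a dyadic interval is the total degree of the lines in $S$ that cover it. Call $S$ *admissible* if, for every dyadic $I$, the loads on $I$ and its ancestors sum to at most

$$B+\sigma\cdot\operatorname{depth}(I). \tag{15}$$

The allowance grows with depth so that long lines cannot use up the budget of the many short intervals below them.

**Lemma 6.** There are constants $\sigma,\gamma,\Lambda>0$, depending only on $D,N_0,K_0$, such that for all $B\ge0$,

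$$\Big|\sum_{S\text{ admissible}}\mathfrak m(S)-\Phi(1)\Big|\le2\Lambda e^{-\gamma B}Z.$$

*Proof.* By Möbius inversion, the indicator of admissibility is $\chi(S)=\sum_{A\subseteq S}c_A$, with $c_\emptyset=1$ and $|c_A|\le2^{|A|}$. By (14), (12) and absolute convergence, it suffices to prove

$$\sum_{A\ne\emptyset}|c_A|\prod_{e\in A}w_e\le2\Lambda e^{-\gamma B}. \tag{16}$$

The coefficient $c_A$ depends only on the values of $\chi$ on subsets of $A$. We may therefore restrict to an arbitrary finite family of lines.

Set $\gamma=1/(4D)$. Introduce a separate Boolean variable $x_{e,I}$ for each interval $I$ covered by $e$, and give it weight $v_e=K_0e^{-2\gamma d(e)}$. The weight of a monomial is the product of the weights of its variables. The norm of a polynomial is the weighted sum of its absolute coefficients. This norm is submultiplicative.

We have $v_e^i\ge w_e$ for $1\le i\le D$. So identifying all $x_{e,I}$ with one variable $x_e$ of weight $w_e$, and reducing by $x_e^2=x_e$, does not increase the norm of a multilinear polynomial. It is thus enough to bound $\|\chi-1\|$ in the separate variables.

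For a subset $A$ of the lines covering $I$, let $d(A)$ be its total degree, and put

$$\delta_A=\prod_{e\in A}x_{e,I}\prod_{e\text{ covers }I,\ e\notin A}(1-x_{e,I}).$$

Then $\sum_A\delta_A=1$, and

$$\sum_A\|\delta_A\|e^{\gamma d(A)}=\prod_{e\text{ covers }I}\big(1+v_e+v_ee^{\gamma d(e)}\big)\le\Lambda:=e^{2K_0N_0/\gamma}. \tag{17}$$

Choose $\sigma$ so that $6\Lambda e^{-\gamma\sigma}=1$. Let $\chi_I^a$ be the indicator of admissibility for the subtree rooted at $I$, with budget $a\ge0$ at its root. If $I_0,I_1$ are the children of $I$, then

$$\chi_I^a-1=-\sum_{d(A)>a}\delta_A+\sum_{d(A)\le a}\delta_A\Big(\chi_{I_0}^{a-d(A)+\sigma}\,\chi_{I_1}^{a-d(A)+\sigma}-1\Big).$$

For a cell the second sum is absent.

We show by induction from the cells that $\|\chi_I^a-1\|\le2\Lambda e^{-\gamma a}$. By (17), the first sum has norm at most $\Lambda e^{-\gamma a}$.

In the second sum, the induction hypothesis puts each child factor within $\eta=\frac13e^{-\gamma(a-d(A))}\le\frac13$ of $1$. The bracket thus has norm at most $2\eta+\eta^2\le e^{-\gamma(a-d(A))}$. By (17), the second sum also has norm at most $\Lambda e^{-\gamma a}$. This completes the induction.

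At the root, with $a=B$, we obtain (16). ∎

## 6. The algorithm: proof of Theorem 1

Choose $B=O(\log(1/\varepsilon))$ so that the error in Lemma 6 is at most $\varepsilon Z/10$. We evaluate the admissible sum in one sweep of increasing $x$, treating both branches together.

**Three states per line.** Let $Q_e(x)$ be (11) restricted to coordinates below $x$, and let $\alpha_e(x)=\int^xa_e$. Define

$$\psi_e^0=1,\qquad\psi_e^1=e^{Q_e(x)}\alpha_e(x),\qquad\psi_e^2=e^{Q_e(x)}-1.$$

Since $\partial_xQ_e=\alpha_ea'_e$ and $\alpha_e^2=0$, these satisfy, in integrated form,

$$\partial_x\psi_e^1=(\psi_e^0+\psi_e^2)\,a_e(x),\qquad\partial_x\psi_e^2=\psi_e^1\,a_e'(x). \tag{18}$$

**The impurity.** Suppose $P$ involves only coordinates below $x$. Contour-order each monomial of $P$ together with the observables already passed, and insert the impurity propagators. This gives a sign, a forward product $U_+$ and a backward product $U_-$.

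Define $\rho_x(P)$ by linear extension of $\pm U_+\rho_*U_-$, using the impurity part of $\rho_*$. Store separately the two parities of the number of odd factors in $U_+$. Advancing $x$ multiplies $\rho_x$ on both sides by propagators. Appending a generator or an observable at $x$ multiplies it on the left or right, according to the branch, with a sign fixed by the parities. At the end, $\operatorname{Tr}\rho_t(P)=\Phi_0(P)$.

**The sweep.** Assign to a cell $c$ the constraints (15) for all $I\supseteq c$. They involve only lines whose span contains $c$. For each set $A$ of such lines that obeys these constraints, and each $q\in\{0,1,2\}^A$, store for $x\in c$

$$\sum_{S'}\rho_x\Big(\prod_{e\in S'}(e^{Q_e}-1)\prod_{e\in A}\psi_e^{q_e}(x)\Big).$$

The sum is over sets $S'$ of lines whose spans end before $c$, such that $S'\cup A$ obeys the constraints of all earlier cells. Products are taken in a fixed order.

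Inside a cell, (18) gives a closed linear differential equation for these matrices. At a cell boundary we do the following:

1. Sum over the lines whose spans end there. Each must be absent or in state $2$.
2. Introduce the lines whose spans begin there. Each is absent or in state $0$.
3. Keep only the sets that obey the constraints of the new cell.

Outside $[-\beta/2,t]$ the differential equation is trivial. After the last cell, the trace is exactly $\sum_{S\text{ admissible}}\mathfrak m(S)$.

**Number of states.** Every stored set has total degree at most $W=B+\sigma(L+1)$. At most $N_1=(L+2)N_0$ lines of each degree have a span containing a given cell. For every $a>0$, the number of pairs $(A,q)$ is therefore at most

$$e^{aW}\prod_{d\ge1}(1+3e^{-ad})^{N_1}\le e^{aW+3N_1/a}.$$

Optimizing over $a$ gives

$$e^{2\sqrt{3N_1W}}=T^{O(1)}\exp O\Big(\sqrt{\log T\,\log(1/\varepsilon)}\Big).$$

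**Precision.** Each row of the differential equation has $O(W)$ entries. On each time piece they are analytic, and bounded by $O(1)$ within complex distance $1/W$. The whole sweep amplifies errors by at most $e^{\mathrm{poly}(T,W)}$. Since $Z\ge e^{-O(T)}$, Taylor stepping with $\mathrm{poly}(T,W)$ steps, terms and bits gives error at most $\varepsilon Z/10$.

It remains to compute the matrices $R$ and the Taylor coefficients of the functions $k$ to $p=\mathrm{poly}(T,W)$ bits.

- In case (a) they come from explicit matrix functions of $h$, computable in time $\mathrm{poly}(n,T,p)$.
- In case (b) they come from integrals along real intervals or triangle sides. Discard the part within distance $2^{-\mathrm{poly}(T,p)}$ of the real vertices. Cut the rest into panels whose length is a small multiple of $\min(r,1/T)$. There are $\mathrm{poly}(T,p)$ panels. The integrand is holomorphic on a proportional neighbourhood of each, so Gaussian quadrature converges geometrically.

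Run the algorithm once with $O$ and once with $O=1$. This gives $\Phi(1)$ and $Z$, each to error $\varepsilon Z/5$. Since $|\Phi(1)|\le Z$, the ratio is within $\varepsilon$ of $G$. ∎

## 7. Hardness in equilibrium: proof of Theorem 2

We build a Feynman clock [15] whose steps are selected by resonance. The added particle supplies all the energy.

**Steps.** Take a BQP circuit over a finite set of two-qubit gates, amplified so that its acceptance probability $p$ is exponentially close to $0$ or $1$. Execute it with a *head* that holds at most two qubits.

Step $i$, for $1\le i\le N$, consumes a head wire $c_{i-1}$. It produces a new head wire $c_i$ and a *waste* wire. It also either consumes one data wire (a *load*) or produces a new one (a *store*). Every step thus has four ports. Each wire is produced at most once and consumed at most once.

Step $i$ applies a linear map $U_i$ from a fixed finite list. A qubit is initialized by storing $|0\rangle$. A gate uses two loads and two stores. These maps are isometries. The last step loads the output qubit and applies $|1\rangle\langle1|$.

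A wire carrying $k$ qubits is represented by one fermion in $2^k$ modes. Waste wires and $c_0$ have one mode each. Define

$$\Theta_i=\sum_{\rm in,out}\langle{\rm out}|U_i|{\rm in}\rangle\prod a^\dagger_{\rm out}\prod a_{\rm in}.$$

**Interaction.** There are finitely many types of step. For each type, port and basis label, sum the corresponding annihilation operators over all steps of that type. This gives $O(1)$ *collective* operators. Substitute them in the formula for $\Theta_i$, sum over types, and add the adjoint. Call the resulting quartic operator $Y$.

Expand $Y$ according to the wires assigned to the ports. Apart from adjoints, there are $O(N^4)$ terms. Each has a vector $v\in\mathbb Z^{\rm wires}$ that counts outputs minus inputs. Each contains exactly one waste wire, which belongs to some step $i$ of the same type. Let $v_i$ be the vector of $\Theta_i$. If $v=v_i$, the term uses the four wires of step $i$ at their own ports, so it equals $\Theta_i$.

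**Energies.** We choose positive integer wire energies $E$ such that $E\cdot v_i=0$ for all $i$, and $E\cdot v\ne0$ for every other term.

Let $M$ exceed the number of terms. Give each non-waste wire $w$ a variable $X_w\in\{1,\dots,M\}$. Set $E_w=X_w$ on data wires and $E_{c_i}=X_{c_i}+3M(N-i)$ on head wires. The equations $E\cdot v_i=0$ then determine the waste energies, which are positive.

For any other term, $v-v_i$ is nonzero and vanishes on waste wires. So $E\cdot v=E\cdot(v-v_i)$ is a nonconstant affine function of $X$. Fix the variables one at a time. Each term forbids at most one value of the last variable on which it depends, so a valid choice always exists.

**Hamiltonian.** Let $H=H_0+\lambda Y$, where $H_0=\sum_wE_wn_w$ and $n_w$ counts the fermions on wire $w$. Take $\lambda\|Y\|\le1/2$.

The operator $Y$ annihilates the vacuum, and $H\ge1/2$ on its orthogonal complement. So for $\beta$ a large multiple of the number of modes, $\rho_\beta$ is exponentially close to the vacuum. With $d=a_{c_0}$ and $\psi_0=d^\dagger|{\rm vac}\rangle$, the Green's function is exponentially close to $\langle\psi_0|e^{-iHt}|\psi_0\rangle$.

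We have $e^{-2\pi iH_0}=1$. By the choice of energies, the average of $e^{iH_0s}Ye^{-iH_0s}$ over one period is $\bar Y=\sum_i(\Theta_i+\Theta_i^\dagger)$. A first-order Dyson expansion over one period, followed by telescoping, gives

$$\|e^{-2\pi ikH}-e^{-2\pi ik\lambda\bar Y}\|=O(k\lambda^2\|Y\|^2)\qquad(k\in\mathbb N). \tag{19}$$

**Readout.** Put $\psi_i=\Theta_i\cdots\Theta_1\psi_0$ and $\psi_{-1}=0$. Each occupied wire holds exactly one fermion, so reordering signs do not depend on the qubit values. The vectors $\psi_0,\dots,\psi_N$ are orthogonal. They have norm one, except that $\|\psi_N\|^2=p$. Moreover,

$$\bar Y\psi_i=\psi_{i-1}+\psi_{i+1}\quad(i<N),\qquad\|\bar Y\psi_N-\psi_{N-1}\|=\sqrt{1-p}.$$

Let $A_q(s)$ be the return amplitude at an endpoint of the path with $q$ vertices, evolving under its adjacency matrix. By Duhamel's formula, $\langle\psi_0|e^{-is\bar Y}|\psi_0\rangle$ is within $s\sqrt p$ of $A_N(s)$, and within $s\sqrt{1-p}$ of $A_{N+1}(s)$.

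The path has eigenvalues $2\cos\frac{\pi j}{q+1}$, with endpoint weights $\frac2{q+1}\sin^2\frac{\pi j}{q+1}$. Exactly one of our two paths has a zero eigenvalue, and its weight is at least $2/(N+2)$. All nonzero eigenvalues have modulus at least $2/(N+2)$. Hence the averages of $A_N$ and $A_{N+1}$ over $[0,2(N+2)^2]$ differ by at least $1/(N+2)$.

Both functions are 2-Lipschitz. A grid search therefore finds an $s$ in that interval with $|A_N(s)-A_{N+1}(s)|\ge1/(2N+4)$. Take $t=2\pi k$ and $\lambda=s/t$, with $k$ a sufficiently large polynomial. By (19), estimating the Green's function to error $1/(10N+20)$ decides the instance.

**Standard form.** Apply a particle–hole transformation to the waste modes of the store steps. Then $Y$ conserves particle number. The operator $H_0$ remains quadratic and number-conserving, up to a constant. Take the impurity to be the span of $d$ and the collective modes, which has bounded dimension. After division by a polynomial, $H$ has the form (1), and $\beta$ and $t$ remain polynomial. ∎

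Jiang et al. [5] prepare $\rho_\beta$ to trace distance $\varepsilon$ in quantum time $\mathrm{poly}(n,\beta,1/\varepsilon)$. Together with Hamiltonian simulation and the Hadamard test, this shows that the promise version of the problem in Theorem 2 is BQP-complete.

## 8. Scope

The exponents in Theorem 1 grow with the impurity size and are not optimized. The theorem concerns one call to an impurity solver. It does not address convergence of the mean-field iteration, or regularity of the baths that the iteration produces. Part (a) needs no regularity. So for a fixed impurity size, and polynomially bounded $\beta$ and $1/\varepsilon$, the imaginary-time impurity solver admits no superpolynomial quantum speedup.
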